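# The balanced state of random threshold networks: a proof for sparse and dense graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Van Vreeswijk and Sompolinsky predicted that a random network of threshold neurons, each with $K$ inputs of strength $K^{-1/2}$, settles into a *balanced state*. Renart et al. predicted that in dense networks of $N$ neurons this state has average correlations of order $1/N$. We prove both predictions for the original models, under a stability condition, whenever $K\to\infty$ and $K/N\to p\in[0,1)$. At times $1\ll t\ll\log N$ we identify the law of a neuron, the distribution of firing rates and the leading constant of the correlations. For excitatory–inhibitory networks, including those with the standard parameters, the results hold from any initial state of the recurrent neurons. For these networks, balance and the $O(1/N)$ bound hold uniformly in time. The main tool is a path-integral decoupling lemma that does not depend on the strength of the feedback.

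## 1. The problem

### The model

Let $\mathcal P$ be a finite set of recurrent populations and let $X$ be an external population. Throughout, $a\in\mathcal P$ and $b\in\mathcal P\cup\{X\}$. Population $b$ is a set $V_b$ of $N$ neurons, and $V=\bigcup_bV_b$. Let $K=K_N$ satisfy
$$K\to\infty,\qquad K/N\to p\in[0,1).$$

Each recurrent neuron $i$ has a row $\xi_i\in\{0,1\}^V$ of incoming connections. The rows are independent with law $\mu=\mathrm{Bernoulli}(K/N)^{\otimes V}$, and $\xi$ denotes the whole graph. In configuration $\sigma\in\{0,1\}^V$, a neuron of $V_a$ with row $\omega$ receives the input
$$h_a(\omega,\sigma)=K^{-1/2}\sum_bJ_{ab}\sum_{j\in V_b}\omega_j\sigma_j+\sqrt K f_a-\theta_a ,$$
where $J_{ab},f_a,\theta_a$ are real constants.

Each neuron of $V_b$ has an independent Poisson clock of rate $\lambda_b>0$. When the clock of $i\in V_a$ rings at time $t$, its state becomes $\mathbf 1\{h_a(\xi_i,\sigma(t-))>0\}$. An external neuron instead takes a fresh $\mathrm{Bernoulli}(m_X)$ value, where $0<m_X<1$. The model of van Vreeswijk and Sompolinsky [19, 20] is the case $J_{aX}=0$. The model of Renart et al. [15] is the case $f_a=0$, $p>0$.

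Put $M_b=N^{-1}\sum_{j\in V_b}\sigma_j$. Initial states are deterministic, with $M_X(0)\to m_X$. We write $h_a=U_a+\zeta_a$, where
$$U_a=\sqrt K\Big(\sum_bJ_{ab}M_b+f_a\Big)-\theta_a,\qquad \zeta_a(\omega,\sigma)=K^{-1/2}\sum_bJ_{ab}\sum_{j\in V_b}\Big(\omega_j-\frac KN\Big)\sigma_j .$$
There are three difficulties. The feedback through $U_a$ has diverging gain, the quenched term $\zeta_a$ does not vanish, and the response is discontinuous.

### Previous results

The mean-field theory of [19, 20] assumes that the inputs of a neuron are independent. The usual justification is the tree argument of Derrida, Gardner and Zippelius [5] for extreme dilution, $K\ll\log N$. The dense theory [15] is a self-consistent expansion. See [6, 8] for refinements.

The rigorous literature treats strong feedback and quenched Gaussian inputs separately.

* **Strong feedback.** MacLaurin and Vilanova [11, 12] prove limit theorems for balanced networks with non-random all-to-all couplings and Lipschitz responses. Their networks start on the balanced manifold and run for a fixed time. Quiñinao and Touboul [14] formulate the collapse onto balance as a conjecture for diffusions, and prove an iterated limit in a one-dimensional model. In Stiefel's Hawkes networks on random graphs [17], the cancellation is built into the sign distribution of the synapses.
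* **Quenched Gaussian inputs.** Dynamical mean-field limits are known for couplings of variance $1/N$ and mean zero or $O(1/N)$ [3, 4, 7, 13]. The most recent results are those of Arnese and Hu [2] and Touboul [18], for diffusions on fixed time intervals. Here the mean coupling has order $\sqrt K/N$.

To my knowledge, no previous proof covers the balanced state on a random graph beyond extreme dilution, or the correlation formula of [15].

### Method

The starting point is the path-integral representation of Schmutz [16]. He writes the law of a neuron with memory as a sum over its event histories, each weighted with the mean field held fixed. We use this idea twice.

Applied to the whole network, it shows that histories partition the set of graphs into product sets. We deduce from this that the rows, taken collectively, behave as if they were independent of the activity. Applied to one neuron, it gives a closed equation for the limit.

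Factorization over rows also appears in [2, 3], and is the rectangle property of communication protocols [10]. Our uniqueness proof uses Krasnosel'skii's concavity method [9].

## 2. Results

An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(N^{-A})$ for every $A$. We write "$Z_N=o(1)$ w.o.p." if $|Z_N|\le\varepsilon$ w.o.p. for every $\varepsilon>0$. Such bounds will be uniform in the deterministic times involved, so polynomial union bounds are allowed. Constants $c,C>0$ do not depend on $N$. The horizon $T=T_N\ge1$ is any sequence with $T=o(\log N)$.

The first theorem needs no assumption on the parameters. It is a form of Amari's local chaos hypothesis [1].

**Theorem 1 (Gaussian inputs).** Let $v_a(t)=(1-K/N)\sum_bJ_{ab}^2M_b(t)$ and fix $v_0>0$. W.o.p., uniformly over $y\in\mathbb R$ and over $t\le T$ with $v_a(t)\ge v_0$,
$$\frac1N\#\Big\{i\in V_a:\ h_a(\xi_i,\sigma(t))\le U_a(t)+y\sqrt{v_a(t)}\Big\}=\Phi(y)+o(1),$$
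where $\Phi$ is the standard normal distribution function.

From now on assume that $J=(J_{aa'})_{a,a'\in\mathcal P}$ is invertible. Put $e_a=f_a+J_{aX}m_X$, and assume that the solution of the balance equation $Jm+e=0$ lies in $(0,1)^{\mathcal P}$. Define
$$v_a=(1-p)\sum_bJ_{ab}^2m_b,\quad w_{ab}=\frac{(1-p)J_{ab}^2}{v_a},\quad z_a=\Phi^{-1}(m_a),\quad u_a^*=z_a\sqrt{v_a}.$$
Note that $\sum_bw_{ab}m_b=1$. The point $u^*$ is the unique equilibrium of the *fast equation*
$$\dot u_a=\sum_{a'\in\mathcal P}J_{aa'}\lambda_{a'}\big(\Phi(u_{a'}/\sqrt{v_{a'}})-m_{a'}\big).\tag{1}$$

**Condition (S).** The point $u^*$ is asymptotically stable for (1). Moreover, for some fixed $t_0\ge0$, w.o.p. $U(t_0)$ lies in a fixed compact subset of its basin of attraction.

Condition (S) holds with $t_0=0$ if $u^*$ is linearly stable and $U(0)$ is close enough to $u^*$. Theorem 3 gives conditions under which it holds from any initial state.

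The predicted limit is as follows. Let $r_b(t)$ be the last point at or before $t$ of a rate-$\lambda_b$ Poisson process on $\mathbb R$. Let $\bar\sigma_X$ be a stationary external neuron. We seek centered stationary Gaussian processes $Z_a$ of variance one, independent of the $r_a$, such that
$$\bar\sigma_a(t)=\mathbf 1\{z_a+Z_a(r_a(t))>0\},\qquad \mathbb E Z_a(s)Z_a(t)=\sum_bw_{ab}\,\mathbb E\bar\sigma_b(s)\bar\sigma_b(t).\tag{2}$$
Call a solution *active* if $\mathbb P(\bar\sigma_a(0)\ne\bar\sigma_a(t))\ge c\min(1,|t|)$ for all $a,t$. If all $J_{aX}=0$, there is also a frozen solution, constant in time, which must be excluded.

The predicted firing rates are, for a standard normal $Z$,
$$\nu_a=\Phi\Big(\frac{z_a+\sqrt{\rho_a}Z}{\sqrt{1-\rho_a}}\Big),\qquad \rho_a=\sum_bw_{ab}q_b,\qquad q_a=\mathbb E\nu_a^2,\qquad q_X=m_X^2.\tag{3}$$
Finally, put $\alpha_a=-\sum_{a'}(J^{-1})_{aa'}J_{a'X}$ and $\alpha_X=1$. Define the average covariance
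$$C_{ab}(t)=N^{-2}\sum_{i\in V_a,\ j\in V_b,\ j\ne i}\operatorname{Cov}(\sigma_i(t),\sigma_j(t)\mid\xi).$$

**Theorem 2 (the balanced state).** Assume (S). Then (2) has an active solution, and the law of each $\bar\sigma_a$ is unique among active solutions. System (3) has a unique solution with $0\le q_a<m_a$. If $t_N\to\infty$ and $t_N=o(\log N)$, the following hold.

**(a) Balance.** W.o.p., $\sup_{t_0+1\le t\le T}|U(t)-u^*|=o(1)$.

**(b) Law of a neuron.** For fixed $s_1,\dots,s_\ell\in\mathbb R$, the empirical law of $(\sigma_i(t_N+s_l))_{l\le\ell}$ over $i\in V_a$ converges to the law of $(\bar\sigma_a(s_l))_{l\le\ell}$. The convergence is almost sure under any coupling of the different $N$.

**(c) Firing rates.** The empirical law of $\mathbb P(\sigma_i(t_N)=1\mid\xi)$ over $i\in V_a$ converges weakly, in probability, to the law of $\nu_a$.

**(d) Quenched propagation of chaos.** Choose a fixed number of neurons independently and uniformly from prescribed recurrent populations. Given $\xi$ and this choice, consider the joint law of their vectors in (b). Its total variation distance from the product of its marginals tends to zero in probability.

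**(e) Correlations.** If $p>0$, then in $L^1$,
$$N\,C_{ab}(t_N)\longrightarrow\alpha_a\alpha_b\,m_X(1-m_X)-\mathbf 1_{a=b}\,(m_a-q_a).$$

**Theorem 3 (arbitrary initial states).** Let $\mathcal P=\{E,I\}$, with $J_{EE},J_{IE}>0>J_{EI},J_{II}$. Assume
$$\det J>0,\qquad\lambda_I\ge\lambda_E,\qquad0<e_I<|J_{II}|-J_{IE}.\tag{4}$$

**(a)** There are constants $t_0,L$ such that $|U(t)|\le L$ w.o.p. for each $t\ge t_0$, with bounds uniform over all $t\in[t_0,\infty)$. If $p>0$, then $\sup_{t\ge t_0}\mathbb E|C_{ab}(t)|\le C/N$.

**(b)** Put $g_a(u)=\lambda_a(\Phi(z_a+u/\sqrt{v_a})-m_a)$. Suppose also that $J_{EE}g_E'(0)<|J_{II}|g_I'(0)$, and that for some $\gamma>0$,
$$(\gamma J_{IE}-J_{EE})|g_E(-\gamma u)|<(\gamma|J_{II}|-|J_{EI}|)|g_I(-u)|\quad\text{for all }u>0.\tag{5}$$
Then (S) holds, whatever the initial states of the recurrent neurons.

**(c)** The conditions in (b) hold if $\lambda_I/\lambda_E$ is large enough. Together with (4), they hold for every $\lambda_I\ge\lambda_E$ at the standard parameters
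$$J=\begin{pmatrix}1&-2\\1&-1.8\end{pmatrix},\qquad e=(1,\,0.8)\,m_0,\qquad0<m_0\le\tfrac12 .$$
Here the drive may be constant ($f=e$, $J_{\cdot X}=0$), or may come from the external population ($f=0$, $J_{\cdot X}=(1,0.8)$, $m_X=m_0$).

We do not claim Theorems 1 and 2 at times of order $\log N$ or longer. Theorem 3(a) has no such restriction.

## 3. Decoupling the graph from the activity

**Lemma 4.** Let $N\ge4$ and $n\le N$. Let $\xi_1,\dots,\xi_n$ be independent with law $\mu$, of full support on a finite set $\Omega$. Partition $\Omega^n$ into product sets, and let $A=A_1\times\dots\times A_n$ be the part containing $(\xi_i)$. Let $B\subset\Omega$ be any function of $A$, and put $n_*=\#\{i:\mu(A_i)<N^{-1/8}\}$. With probability at least $1-4\exp(-N^{1/4})$,
$$\Big|\sum_i\mathbf 1_B(\xi_i)-n\mu(B)\Big|\le3N^{3/4}+n_*.$$

*Proof.* Put $\eta=N^{-1/2}$ and
$$\Lambda(\omega)=\prod_i\Big(1-\eta+\eta\frac{\mathbf 1_{A_i}(\omega)}{\mu(A_i)}\Big).$$
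A part $A$ has probability $\prod_i\mu(A_i)$. Since the parts form a partition, for each $\omega$,
$$\mathbb E\Lambda(\omega)=\sum_A\big((1-\eta)\mu+\eta\delta_\omega\big)^{\otimes n}(A)=1.$$
By Markov's inequality, $1+\int\Lambda\,d\mu\le\exp(N^{1/4})$ outside an event of probability at most $2\exp(-N^{1/4})$.

Let $R_i=\mathbf 1_{A_i}/\mu(A_i)$ if $\mu(A_i)\ge N^{-1/8}$, and $R_i=0$ otherwise. Then $|R_i-1|\le N^{1/8}$ and $\Lambda\ge\prod_i(1+\eta(R_i-1))$. Using $\log(1+y)\ge y-y^2$ for $y\ge-1/2$, we obtain
$$\sum_i(R_i-1)\le\eta^{-1}\log(1+\Lambda)+N^{3/4}.$$
Integrate over $B$, extend the nonnegative right side to $\Omega$, and apply Jensen's inequality. This gives
$$\sum_i\mu(B\mid A_i)\le n\mu(B)+2N^{3/4}+n_*.$$
The same bound for $B^c$ gives the matching lower bound.

Given $A$, the $\xi_i$ are independent with laws $\mu(\cdot\mid A_i)$, and $B$ is fixed. By Hoeffding's inequality, $\sum_i\mathbf 1_B(\xi_i)$ is within $N^{3/4}$ of $\sum_i\mu(B\mid A_i)$ except with probability $2e^{-2\sqrt N}$. ∎

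We will use a fixed number of *replicas*. These are runs with the same graph and initial state, but independent clocks and external values. The *history* $H$ consists of all trajectories in all replicas on $[0,T]$.

**Proposition 5.** Let $S\subset V_a$ be determined by the clocks. Let $B\subset\{0,1\}^V$ be determined by the clocks and the history. Then
$$\frac1N\sum_{i\in S}\big(\mathbf 1_B(\xi_i)-\mu(B)\big)=o(1)\quad\text{w.o.p.},$$
with bounds independent of the rules defining $S$ and $B$.

*Proof.* Condition on the clocks and the external trajectories. Let $n_0$ be the total number of rings of recurrent neurons up to time $T$. W.o.p., $n_0\le CNT$. A candidate history is specified by the outcomes of these rings, so there are at most $2^{n_0}$ candidates.

For a candidate $H$ and $i\in V_a$, let $A_i(H)$ be the set of rows $\omega$ such that
$$H_i(t)=\mathbf 1\{h_a(\omega,H(t-))>0\}$$
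at every ring $t\le T$ of $i$, in every replica. By induction over the rings, the network produces $H$ if and only if $\xi_i\in A_i(H)$ for all recurrent $i$. The weight of a history in the path integral is therefore
$$\mathbb P(H)=\prod_i\mu(A_i(H)).$$

The histories of weight less than $2^{-n_0}e^{-N}$ have total probability at most $e^{-N}$. For every other history,
$$\#\{i:\mu(A_i(H))<N^{-1/8}\}\le\frac{8(n_0+N)}{\log N},$$
and this is $o(N)$ when $n_0\le CNT$.

Now condition also on the rows outside $S$. The histories partition the possible values of $(\xi_i)_{i\in S}$ into the product sets $\prod_{i\in S}A_i(H)$. Apply Lemma 4. ∎

**Proof of Theorem 1.** W.o.p. the run has fewer than $N^2$ jumps before $T$. Fix $y$. For each successive configuration $\sigma(t)$, apply Proposition 5 with $S=V_a$ and
$$B=\{\omega:\zeta_a(\omega,\sigma(t))\le y\sqrt{v_a(t)}\}.$$
For fixed $\sigma(t)$ and $\omega\sim\mu$, the variable $\zeta_a$ is a sum of independent centered terms bounded by $CK^{-1/2}$, with total variance $v_a(t)$. The Berry–Esseen theorem gives $|\mu(B)-\Phi(y)|\le C(Kv_0)^{-1/2}$. Take a union bound over the configurations. A finite grid of values of $y$ and monotonicity give uniformity in $y$. ∎

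## 4. The mean input: proof of Theorem 2(a)

The definitions give the identity
$$M_a-m_a=\alpha_a(M_X-m_X)+K^{-1/2}\big(J^{-1}(U+\theta)\big)_a.\tag{6}$$
Let $F_a(t)$ be the fraction of $V_a$ with positive input, and put $F_X=m_X$. Compensating the jumps,
$$U(t)=U(0)+\sqrt K\int_0^t\beta(s)\,ds+\mathcal M(t),\qquad\beta_a=\sum_bJ_{ab}\lambda_b(F_b-M_b),\tag{7}$$
where $\mathcal M$ is a martingale and $|\beta|\le C$.

On any deterministic time interval of length at most $N$, w.o.p.,
$$\sup_t|M_X(t)-m_X|=o(1),\qquad\sup_{|t-s|\le K^{-1/2}}|\mathcal M(t)-\mathcal M(s)|=o(1).\tag{8}$$
For the first bound, apply Hoeffding's inequality on a time grid of mesh $1/N$. W.o.p. there are at most $\sqrt N$ rings between consecutive grid points.

For the second, the jumps of $\mathcal M$ have size at most $C\sqrt K/N\le CN^{-1/2}$ and total rate at most $CN$. Its predictable quadratic variation over time $K^{-1/2}$ is thus at most $CN^{-1/2}$. Bernstein's inequality for martingales bounds the probability of an oscillation larger than $\varepsilon\le1$ by $C\exp(-c\varepsilon^2\sqrt N)$. A union bound proves (8).

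Let $\varphi_s$ be the flow of (1). Enlarge the compact set in (S) to a compact subset $\mathcal K$ of the basin that contains a ball around $u^*$. Fix $\varepsilon$ smaller than the radius of that ball. Attraction is uniform on compact subsets of the basin, so there is $s_*>0$ with
$$|\varphi_s(u)-u^*|\le\varepsilon/2\qquad(u\in\mathcal K,\ s\ge s_*).$$

Work on the events of Theorem 1 and (8), with horizon $T+1$. Suppose $t\le T$ and $U(t)\in\mathcal K$. By (7) and (8), $U$ stays bounded by a constant on $[t,t+2s_*/\sqrt K]$. On that interval, (6) gives $M_b=m_b+o(1)$, so Theorem 1 gives
$$F_a=\Phi(U_a/\sqrt{v_a})+o(1).$$
Thus $\beta$ equals the Lipschitz vector field of (1), evaluated at $U$, up to $o(1)$. Grönwall's lemma yields
$$\sup_{s\le2s_*}\big|U(t+s/\sqrt K)-\varphi_s(U(t))\big|=o(1),$$
uniformly over such $t$. In particular $|U-u^*|\le\varepsilon$ on $[t+s_*/\sqrt K,\,t+2s_*/\sqrt K]$, and $U(t+s_*/\sqrt K)\in\mathcal K$. Induction from $t=t_0$ proves (a). ∎

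Put $t_1=t_0+1$. In Sections 5 and 6 we assume (S). We then have w.o.p., in every replica,
$$U=u^*+o(1),\qquad M_b=m_b+o(1)\qquad\text{uniformly on }[t_1,T].\tag{9}$$

## 5. A closed equation for the activity

With $n$ replicas, a *point* $x=(k,t)$ consists of a replica index and a time. Write $r_i(x)$ for the point of the last ring of neuron $i$ in replica $k$ at or before $t$. Define $r_b(x)$ likewise from fresh rate-$\lambda_b$ Poisson processes on $\mathbb R$, one for each replica. The symbols $\mathbb P_r,\mathbb E_r$ refer to these fresh processes only.

Define
$$D_b^N(x,x')=\frac1N\sum_{j\in V_b}|\sigma_j(x)-\sigma_j(x')|,\qquad y_a^N=\min\Big(1,\ \frac12\sum_bw_{ab}D_b^N\Big).$$
Both are pseudometrics. For $\mathbf x=(x_1,\dots,x_\ell)$, let $\Sigma_a^N(\mathbf x)$ be the positive semidefinite matrix with entries
$$\sum_b\frac{w_{ab}}N\sum_{j\in V_b}\sigma_j(x_l)\sigma_j(x_{l'})=1-y_a^N(x_l,x_{l'})+o(1).\tag{10}$$
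The equality holds uniformly for times in $[t_1,T]$, by (9).

For $\mathbf s\in\{0,1\}^\ell$ and $(Z_l)\sim\mathcal N(0,\Sigma)$, put
$$\Gamma_a(\mathbf s;\Sigma)=\mathbb P\big(\mathbf 1\{z_a+Z_l>0\}=\mathbf s_l\text{ for all }l\big).$$
This is continuous at every $\Sigma$ with unit diagonal, singular or not, because each event $\{Z_l=-z_a\}$ is null.

**Proposition 6.** Fix $n,\ell$ and $\Delta>0$. Let $W=(\tau,\tau+\Delta]$, with $t_1\le\tau\le T-\Delta$. Let $x_1,\dots,x_\ell$ be deterministic points with times in $W$. Let $S\subset V_a$ be determined by the clocks up to time $\tau$. Then w.o.p.
$$\begin{aligned}&\frac1N\#\{i\in S:\ r_i(x_l)\in W\text{ and }\sigma_i(x_l)=\mathbf s_l\text{ for all }l\}\\&\qquad=\frac{|S|}N\,\mathbb E_r\Big[\mathbf 1\{r_a(x_l)\in W\text{ for all }l\}\ \Gamma_a\big(\mathbf s;\Sigma_a^N(r_a(\mathbf x))\big)\Big]+o(1).\end{aligned}$$
Here a point belongs to $W$ if its time does, and $r_a(\mathbf x)=(r_a(x_l))_l$.

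*Proof.* Fix $\eta\in(0,1)$ with $\Delta/\eta$ an integer. In each replica, cut $W$ into cells $(g,g+\eta]$. If all the points $r_i(x_l)$ lie in $W$, label neuron $i$ by the tuple of cells containing them. The number of labels is bounded independently of $N$.

Let $S_L$ be the set of neurons of $S$ with label $L$. It is determined by the clocks. The rings after $\tau$ are independent of $S$, so Hoeffding's inequality gives, w.o.p.,
$$|S_L|/N=(|S|/N)\,\mathbb P_r(r_a(\mathbf x)\text{ has label }L)+o(1).\tag{11}$$

Fix $L$. For $\mathbf x'$ in the product of the closures of its cells, put
$$B(\mathbf x')=\big\{\omega:\mathbf 1\{h_a(\omega,\sigma(x_l'))>0\}=\mathbf s_l\text{ for all }l\big\}.$$
Let $B^-$ and $B^+$ be the intersection and the union of these sets. The state $\sigma_i(x_l)$ is set by the input just before $r_i(x_l)$. Hence $i\in S_L$ is counted if $\xi_i\in B^-$, and only if $\xi_i\in B^+$. By Proposition 5, the number counted lies between $|S_L|\mu(B^-)-o(N)$ and $|S_L|\mu(B^+)+o(N)$.

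We claim that w.o.p., uniformly in $\mathbf x'$ and with $C$ independent of $\eta$,
$$\mu(B(\mathbf x'))=\Gamma_a(\mathbf s;\Sigma_a^N(\mathbf x'))+o(1),\qquad\mu(B^+\setminus B^-)\le C\eta^{1/4}+o(1).\tag{12}$$
Since $B^-\subset B(\mathbf x')\subset B^+$, this suffices. Indeed, average over $\mathbf x'=r_a(\mathbf x)$ conditioned on the label $L$, use (11), sum over $L$, and let $\eta\to0$.

To prove (12), fix the history and let $\omega\sim\mu$. The vector $(\zeta_a(\omega,\sigma(x_l'))/\sqrt{v_a})_l$ is a sum of independent centered vectors of norm $O(K^{-1/2})$. Its covariance is $\Sigma_a^N(\mathbf x')+o(1)$. Along any sequence of choices for which this matrix converges, the limit has unit diagonal and the Lindeberg theorem applies. With (9) and the continuity of $\Gamma_a$, a subsequence argument gives the first assertion uniformly.

For the second, consider one cell. Let $T_{j1}<\dots<T_{jn_j}$ be the rings of neuron $j$ in it. Then
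$$\sigma_j(t)-\sigma_j(g)=\sum_{k\le n_j}\epsilon_{jk}\mathbf 1\{T_{jk}\le t\},\qquad\epsilon_{jk}\in\{0,\pm1\}.$$
For fixed $k$, the contribution of the $k$-th rings to $\zeta_a(\omega,\sigma(t))-\zeta_a(\omega,\sigma(g))$ uses each $\omega_j$ at most once. Under $\mu$ it is therefore a martingale in $t$, with variance at most $CN^{-1}\#\{j:n_j\ge k\}$. The inequalities of Doob, Minkowski and Cauchy–Schwarz give
$$\Big\|\sup_{g\le t\le g+\eta}|\zeta_a(\cdot,\sigma(t))-\zeta_a(\cdot,\sigma(g))|\Big\|_{L^2(\mu)}\le C\sum_{k\ge1}\sqrt{\frac{\#\{j:n_j\ge k\}}N}\le C\Big(\frac1N\sum_jn_j^3\Big)^{1/2}.$$
The $n_j^3$ are independent, have all moments, and have mean at most $C\eta$. So the right side is at most $C\sqrt\eta$ w.o.p.

The oscillation of $\zeta_a$ in the cell thus exceeds $\eta^{1/4}$ on a set of $\mu$-measure at most $C\eta^{1/2}$. By Berry–Esseen,
$$\mu\{|h_a(\cdot,\sigma(g))|\le2\eta^{1/4}\}\le C\eta^{1/4}+o(1).$$
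Outside these two sets the input keeps its sign throughout the closed cell, since $U_a$ varies by $o(1)$. Summing over the $\ell$ cells proves (12). ∎

## 6. Identification of the limit

Let $G_a(y)$ be the probability that exactly one of two standard normals with correlation $1-y$ exceeds $-z_a$. The derivative of a bivariate normal orthant probability in the correlation is the density at the corner. Hence
$$G_a(y)=\frac1\pi\int_0^y\frac{e^{-z_a^2/(2-u)}}{\sqrt{u(2-u)}}\,du\qquad(0\le y\le1).$$
The function $G_a$ is increasing, and
$$G_a(y)\ge c\sqrt y,\qquad G_a(\kappa y)\ge\sqrt{\frac\kappa{2-\kappa}}\;G_a(y)\quad(0<\kappa\le1).\tag{13}$$
For the second bound, substitute $u\mapsto\kappa u$. The exponential factor does not decrease, and $(2-u)/(2-\kappa u)\ge1/(2-\kappa)$ for $u\le1$.

On $\mathbb T_n=\{1,\dots,n\}\times\mathbb R$, let $\delta((k,s),(k',t))$ equal $\min(1,|t-s|)$ if $k=k'$, and $1$ otherwise. Consider the equation
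$$d_a(x,x')=\mathbb E_r\,G_a\big(y_a(r_a(x),r_a(x'))\big),\qquad y_a=\frac12\sum_bw_{ab}d_b,\tag{14}$$
where $d_X(x,x')=2m_X(1-m_X)\mathbb P_r(r_X(x)\ne r_X(x'))$ is given.

### 6.1 Uniqueness

**Lemma 7.** Equation (14) has at most one measurable solution such that $c\delta\le d_a\le\min(2m_a,C\delta)$ for all $a$ and some $c,C>0$.

*Proof.* For such a solution, $0\le y_a\le1$. Given two solutions $d,d'$, let $\kappa$ be the largest number in $[0,1]$ with $d_a\ge\kappa d_a'$ for all $a$. The bounds give $\kappa>0$.

Since $y_a\ge\kappa y_a'$, (13) and (14) give $d_a\ge\sqrt{\kappa/(2-\kappa)}\,d_a'$. If $\kappa<1$, this factor lies in $(\kappa,1)$, a contradiction. So $d\ge d'$, and by symmetry $d=d'$. ∎

### 6.2 The network does not freeze

We first record a deterministic inequality. Let $y\le1$ be a measurable pseudometric. Let $x=(k,s)$ with $\tau\le s\le\tau+1$. Let $x'$ be a later point of the same replica, or any point of another replica. Let $\mathcal A$ be the event that $r_a(x)\in(\tau-1,\tau]$ and $r_a(x')\ne r_a(x)$. Then
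$$\mathbb E_r\big[\mathbf 1_{\mathcal A}\,G_a(y(r_a(x),r_a(x')))\big]\ge c\,\delta(x,x')\iint_{[\tau-1,\tau]^2}\sqrt{y((k,u),(k,u'))}\,du\,du'.\tag{15}$$

To see this, note that the event $r_a(x')\ne r_a(x)$ has probability at least $c\delta(x,x')$. Given this event and $r_a(x')$, the time of $r_a(x)$ has density at least $\lambda_ae^{-2\lambda_a}$ on $(\tau-1,\tau]$. Now use $G_a(y)\ge c\sqrt y$. By the triangle inequality for $\sqrt y$, for any point $x''$ the integral $\int_{\tau-1}^\tau\sqrt{y((k,u),x'')}\,du$ is at least half the double integral. This proves (15).

**Lemma 8.** For one run, put
$$Y(\tau)=\min_a\iint_{[\tau-1,\tau]^2}\sqrt{y_a^N(s,t)}\,ds\,dt.$$
There is $c_*>0$ such that $Y(\tau)\ge c_*$ w.o.p. for each $\tau\in[t_1+1,T]$, with bounds uniform in $\tau$.

*Proof.* We may enlarge the horizon by a constant. Since $J$ is invertible, each of its rows has a nonzero entry. Hence $y_a^N\ge c\min_{a'\in\mathcal P}D_{a'}^N$.

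Below we integrate estimates that hold w.o.p. for each pair $(s,t)$. This is legitimate by Fubini's theorem and Markov's inequality: w.o.p., the pairs at which the error exceeds $\varepsilon$ have measure at most $\varepsilon$.

*Start.* Choose $\tau_0\in[t_1+1,t_1+2)$ with $\tau-\tau_0$ a nonnegative integer. Let $s<t$ lie in $[\tau_0-1,\tau_0]$. Let $S$ consist of the neurons of $V_a$ that have the more frequent initial value and do not ring by time $s$. W.o.p., $|S|\ge cN$.

Apply Proposition 6 with $\ell=1$, $W=(s,s+1]$, and the opposite value at time $t$. It gives $D_a^N(s,t)\ge c(t-s)-o(1)$. So $Y(\tau_0)\ge c_0$ w.o.p., for a constant $c_0>0$.

*Step.* Let $\tau'\ge\tau_0$ and $\tau'\le s<t\le\tau'+1$. Apply Proposition 6 with $S=V_a$, $\ell=2$ and $W=(\tau'-1,\tau'+1]$, and sum over $\mathbf s=(0,1),(1,0)$. By (10) and (15),
$$D_a^N(s,t)\ge c(t-s)Y(\tau')-o(1).$$
Taking square roots and integrating gives, for a constant $c_1>0$,
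$$Y(\tau'+1)\ge c_1\sqrt{Y(\tau')}-o(1).$$
By a union bound, this holds w.o.p. simultaneously for $\tau'=\tau_0,\tau_0+1,\dots,\tau-1$.

Put $c_*=\min(c_0,c_1^2/4)$. If $Y(\tau')\ge c_*$, then $Y(\tau'+1)\ge2c_*-o(1)\ge c_*$. Induction completes the proof. ∎

### 6.3 Proof of Theorem 2(b)

We prove convergence for any fixed number $n$ of replicas. Take $T=2t_N$ and shift the origin of time to $t_N$. Fix a countable dense set of times containing the integers and the times of interest.

By Borel–Cantelli, almost surely the conclusions of Proposition 6 and Lemma 8 hold asymptotically for all choices from this set. The same is true of the laws of large numbers for the clocks and the external neurons. Fix such an outcome.

Within a replica, $D_b^N(s,t)$ is at most $1/N$ times the number of rings in $V_b$ between $s$ and $t$. This bound tends to $\lambda_b|t-s|$, locally uniformly. By the triangle inequality, the $D_b^N$ are asymptotically equicontinuous. Every subsequence therefore has a further subsequence along which $D_b^N\to d_b$ locally uniformly on $\mathbb T_n^2$. The limits are continuous pseudometrics with $d_b\le\min(2m_b,C\delta)$, and $d_X$ is the function given after (14).

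Apply Proposition 6 with $S=V_a$ and $W=(-\Delta,\Delta]$. Let $N\to\infty$ along the subsequence, and then let $\Delta\to\infty$. The limiting fraction of neurons with a last ring outside $W$ tends to zero. Hence
$$\frac1N\#\{i\in V_a:\sigma_i(x_l)=\mathbf s_l\ \forall l\}\longrightarrow\mathbb E_r\,\Gamma_a\Big(\mathbf s;\big(1-y_a(r_a(x_l),r_a(x_{l'}))\big)_{l,l'}\Big).\tag{16}$$

With $\ell=2$, this gives (14) on a dense set. Both sides of (14) are continuous, since moving $x$ by $\varepsilon$ changes $r_a(x)$ with probability at most $\lambda_a\varepsilon$. So (14) holds everywhere.

The bound of Lemma 8 passes to the limit at every integer $\tau$, in every replica. Then (14) and (15) give $d_a\ge c\delta$. By Lemma 7, $d$ does not depend on the subsequence or the outcome. Thus (16) holds along the full sequence.

Equation (14) and the class in Lemma 7 are invariant under permutations of replicas, and under a separate time shift in each replica. By uniqueness, $d$ has these invariances too.

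Take $n=1$. By (10), the function $1-y_a$ is positive semidefinite. It is therefore the covariance of a stationary Gaussian process $Z_a$. Define $\bar\sigma_a$ by the first formula in (2). It has mean $m_a$, and (14) gives $\mathbb E\bar\sigma_a(s)\bar\sigma_a(t)=m_a-d_a(s,t)/2$. This is an active solution of (2), and its marginals are given by (16).

Conversely, for any active solution, the functions $\mathbb P(\bar\sigma_a(s)\ne\bar\sigma_a(t))$ solve (14) and satisfy the bounds in Lemma 7. This proves uniqueness and (b). ∎

### 6.4 Proof of Theorem 2(c)–(e)

**(c)** By the invariances above, $d_a(x,x')$ takes a single value when $x,x'$ lie in different replicas. Write it as $2(m_a-q_a)$. Then $0\le q_a<m_a$ and $1-y_a(x,x')=\rho_a<1$. Equation (14) becomes
$$2(m_a-q_a)=G_a(1-\rho_a),$$
which is (3). The proof of Lemma 7, applied to the positive constants $2(m_a-q_a)$, gives uniqueness.

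Replicas are independent given $\xi$. Writing replica indices as superscripts,
$$\frac1N\sum_{i\in V_a}\mathbb P(\sigma_i(t_N)=1\mid\xi)^n=\mathbb E\Big[\frac1N\sum_{i\in V_a}\prod_{k=1}^n\sigma_i^k(t_N)\ \Big|\ \xi\Big].$$
By (16) and bounded convergence, this tends in $L^1$ to the probability that $n$ standard normals with common correlation $\rho_a$ all exceed $-z_a$. That probability is $\mathbb E\nu_a^n$. Convergence of all moments on $[0,1]$ proves (c).

**(d)** Let $\phi_i$ be a fixed function of $(\sigma_i(t_N+s_l))_l$. Using four replicas, put
$$O_N=\frac1N\sum_{i\in V_a}(\phi_i^1-\phi_i^3)(\phi_i^2-\phi_i^4).$$
The limit in (16) is invariant under permutations of replicas, so $\mathbb E|O_N|\to0$. For any function $\Psi$ of one run with $|\Psi|\le1$,
$$\frac1N\sum_{i\in V_a}\operatorname{Cov}(\phi_i,\Psi\mid\xi)^2=\mathbb E[\Psi^1\Psi^2O_N\mid\xi]\le\mathbb E[|O_N|\mid\xi].$$
Take for $\Psi$ a product of indicators concerning the other chosen neurons, and induct on the number of neurons. The vectors take finitely many values, so (d) follows.

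**(e)** Since $|U|\le C\sqrt N$, part (a) gives $U(t_N)\to u^*$ in $L^2$. As $p>0$, (6) shows that $\sqrt N(M_a-\alpha_aM_X)$ at time $t_N$ is a deterministic number plus a term tending to zero in $L^2$.

The process $M_X$ is independent of $\xi$, and $N\operatorname{Var}M_X(t_N)\to m_X(1-m_X)$. By Cauchy–Schwarz,
$$N\operatorname{Cov}(M_a,M_b\mid\xi)\to\alpha_a\alpha_bm_X(1-m_X)\quad\text{in }L^1.$$
Finally,
$$NC_{ab}=N\operatorname{Cov}(M_a,M_b\mid\xi)-\frac{\mathbf 1_{a=b}}N\sum_{i\in V_a}\operatorname{Var}(\sigma_i\mid\xi).\tag{17}$$
By (c), the last average tends to $\mathbb E\nu_a(1-\nu_a)=m_a-q_a$. ∎

## 7. Proof of Theorem 3

### Part (a)

Fix a small $\eta>0$. For every $\sigma$, Chebyshev's inequality gives $\mu(|\zeta_a|\ge L_1)\le C/L_1^2$. The probability that more than $\eta N$ neurons of $V_a$ have $|\zeta_a(\xi_i,\sigma)|\ge L_1$ is thus at most $2^N(C/L_1^2)^{\eta N}$.

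Take $L_1$ large and sum over the $2^{3N}$ configurations. With probability at least $1-e^{-N}$, the graph satisfies, in *every* configuration,
$$U_a>L_1\ \Rightarrow\ F_a\ge1-\eta,\qquad U_a<-L_1\ \Rightarrow\ F_a\le\eta.\tag{18}$$

We use the following consequence of (7) and (8). Let $Q$ be a fixed linear combination of the $U_a$, and let $\beta_Q$ be the same combination of the $\beta_a$. Suppose that on $[t',t]$ we have $\beta_Q\operatorname{sign}Q\le-c$ whenever $|Q|>L'$, where $L'\ge1$. Then, for large $N$,
$$|Q(t)|\le\max\Big\{L'+1,\ |Q(t')|+1-\tfrac c2\sqrt K(t-t')\Big\}.\tag{19}$$
Indeed, integrate (7) from the last time $s$ at which $|Q|\le L'$, or from $s=t'$ if there is none. The jumps are $o(1)$, so $Q$ keeps its sign afterwards. The martingale contributes at most $o(1)(1+\sqrt K(t-s))$.

Since $|Q|\le C\sqrt K$ always, (19) gives $|Q|\le L'+1$ after a bounded time. We apply this twice, on an interval $[t-t_0,t]$ on which (8) holds.

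*The inhibitory input.* Put $P=J_{IE}M_E-|J_{II}|M_I$, so that $U_I/\sqrt K=P+e_I+o(1)$. If $U_I>L_1$, then $P\ge-e_I-o(1)$. By (18) and $\lambda_E\le\lambda_I$,
$$\begin{aligned}\beta_I/\lambda_I&\le J_{IE}(1-M_E)-|J_{II}|(1-\eta-M_I)+o(1)\\&\le J_{IE}-|J_{II}|+e_I+|J_{II}|\eta+o(1).\end{aligned}$$
If $U_I<-L_1$, then $P\le-e_I+o(1)$, and
$$\beta_I/\lambda_I\ge-P-|J_{II}|\eta-o(1)\ge e_I-|J_{II}|\eta-o(1).$$
By (4), for small $\eta$ the first bound is at most $-c$ and the second is at least $c$. So $|U_I|\le L_1+1$ after a bounded time.

*The excitatory input.* Take $Q=|J_{II}|U_E-|J_{EI}|U_I$. The terms in $M_I$ cancel, and
$$Q/\sqrt K=-\det J\,(M_E-m_E)+o(1),\qquad\beta_Q=-\lambda_E\det J\,(F_E-M_E)+o(1).$$
Suppose $|U_I|\le L_1+1$, and put $L'=1+|J_{II}|L_1+|J_{EI}|(L_1+1)$.

* If $Q>L'$, then $U_E>L_1$ and $M_E\le m_E+o(1)$. So $F_E-M_E\ge1-\eta-m_E-o(1)$.
* If $Q<-L'$, then $U_E<-L_1$ and $M_E\ge m_E-o(1)$. So $F_E-M_E\le\eta-m_E+o(1)$.

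For $\eta<\min(m_E,1-m_E)$, (19) applies again. Hence $|U(t)|\le L$ for suitable constants $t_0,L$. None of the probability bounds depends on $t$.

It follows that $\sup_{t\ge t_0}\mathbb E|U(t)|^2\le C$. If $p>0$, then (6) and $\operatorname{Var}M_X\le1/(4N)$ give $\mathbb E\operatorname{Var}(M_b\mid\xi)\le C/N$. Now (17) gives the bound on $C_{ab}$.

### Part (b)

By (a), it suffices to show that $u^*$ is globally asymptotically stable for (1). The two drift computations above apply to (1), with $M_b=m_b$, $F_a=\Phi(u_a/\sqrt{v_a})$ and $L_1$ large. So all forward orbits are bounded.

Move $u^*$ to the origin. Equation (1) becomes
$$\dot u_E=J_{EE}g_E(u_E)-|J_{EI}|g_I(u_I),\qquad\dot u_I=J_{IE}g_E(u_E)-|J_{II}|g_I(u_I).$$
The Jacobian at the origin has positive determinant and negative trace, so the origin is asymptotically stable.

Consider the cone $\{u_I\le0,\ u_E\le\gamma u_I\}$. On its edge $u_I=0$, $u_E<0$, we have $\dot u_I<0$. On its edge $u_E=\gamma u_I<0$, condition (5) says that $\dot u_E-\gamma\dot u_I<0$. The cone is therefore forward invariant.

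A periodic orbit must surround the origin, which is the only equilibrium. It would meet the cone, and hence lie entirely in it, which is impossible. By the Poincaré–Bendixson theorem, every $\omega$-limit set contains the origin. Local asymptotic stability then forces every orbit to converge to it.

### Part (c)

Fix $\gamma>|J_{EI}|/|J_{II}|$. The ratio
$$\frac{|g_E(-\gamma u)|/\lambda_E}{|g_I(-u)|/\lambda_I}$$
does not depend on the clock rates. It is continuous on $(0,\infty)$ with finite limits at both ends, so it is bounded. Both conditions in (b) therefore hold when $\lambda_I/\lambda_E$ is large.

For the standard parameters, $m_E=m_I=m_0$, $\det J=0.2$, and (4) holds. The ratio $v_I/v_E$ equals $4.24/5$ for constant drive and $4.88/6$ for external drive. In both cases it is less than one, which gives $J_{EE}g_E'(0)<|J_{II}|g_I'(0)$.

Take $\gamma=1.4$. In both cases $\kappa=\gamma\sqrt{v_I/v_E}$ lies in $(1,1.3)$. With $\chi(u)=m_0-\Phi(\Phi^{-1}(m_0)-u)$, condition (5) reads
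$$0.4\,\lambda_E\,\chi(\kappa u)<0.52\,\lambda_I\,\chi(u)\qquad(u>0).$$
Since $m_0\le1/2$, the function $\chi$ is concave on $[0,\infty)$, and $\chi(0)=0$. So $\chi(\kappa u)\le\kappa\chi(u)<1.3\,\chi(u)$, which proves (5). ∎
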